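\documentclass[11pt, oneside]{amsart}

\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[paper=a4paper]{geometry}
\usepackage[utf8]{inputenc}

\title{Higher bifurcations of complex H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\fr}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\lo}{{\lambda_0}}
\newcommand{\La}{\Lambda}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Tb}{T_{\mathrm{bif}}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\Bif}{Bif}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
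\newcommand{\diamant}{\medskip\begin{center}$\diamond$\end{center}\medskip}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{mthmA}{Theorem}
\newtheorem{mcorA}[mthmA]{Corollary}
\newtheorem{mthmB}{Theorem}
\newtheorem{mcorB}[mthmB]{Corollary}
\renewcommand{\themthmA}{A.\arabic{mthmA}}
\renewcommand{\themthmB}{B.\arabic{mthmB}}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
In a holomorphic family of polynomial automorphisms of $\C^2$, one generic homoclinic tangency is enough to produce bifurcations of maximal codimension. If the multipliers of periodic orbits depend on $r\geq 2$ independent parameters, we show that such a tangency is accumulated by maps with $r$ independent tangencies and by maps with a tangency of order $r$. We also show that it lies in the support of $(dd^c\chi)^r$, where $\chi$ is the Lyapunov exponent of the measure of maximal entropy. For the full space of generalized H\'enon maps of given degrees, $r$ is the dimension. This confirms a prediction of Dujardin, and implies that for moderately dissipative maps the support of the bifurcation measure is the whole bifurcation locus.
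\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In one complex variable, bifurcations form a hierarchy. A polynomial of degree $d$ has $d-1$ critical points, and any number of them may bifurcate at a given parameter. This is recorded by the Lyapunov exponent $\chi$ of the measure of maximal entropy. The support of $dd^c\chi$ is the bifurcation locus~\cite{demarco}, while the supports of the powers $(dd^c\chi)^k$, which correspond to $k$ simultaneous bifurcations, form a strictly decreasing sequence~\cite{bassanelli-berteloot, dujardin-favre}. The top power is called the \emph{bifurcation measure}.

For polynomial automorphisms of $\C^2$, critical relations are replaced by homoclinic tangencies. Dujardin and Lyubich~\cite{DL} proved that tangencies are dense in the bifurcation locus of any \emph{moderately dissipative} family, that is, when $\abs{\jac f}<d^{-2}$, with $d$ the dynamical degree. Dujardin~\cite{degenerate} then showed that these tangencies can be taken \emph{generic} (quadratic and unfolding with non-zero speed). He also proved that, in the space of all maps of a given degree, some of the hypersurfaces where a tangency persists contain further bifurcations. This led him to predict, at least in the moderately dissipative regime, that the process goes on until the parameters are used up: a dense subset of the bifurcation locus should consist of maps with as many independent tangencies as the dimension of the parameter space. The one-dimensional hierarchy would then collapse. In this paper we prove this prediction, as well as its counterpart for bifurcation currents.

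There are two groups of related results. For real surfaces, Gonchenko, Turaev and Shilnikov~\cite{GTS} perturb any homoclinic tangency to tangencies of arbitrarily high order (see Mints and Turaev~\cite{mints-turaev} for higher dimensions). They choose perturbations freely in an infinite dimensional space, so their theorem does not apply within a prescribed family. For real H\'enon maps, configurations of higher codimension were found in particular regions of parameter space: cubic tangencies by Kiriki and Soma~\cite{kiriki-soma}, and five independent tangencies by Berger and Biebler~\cite{berger-biebler}. For endomorphisms, Astorg and Bianchi~\cite{astorg-bianchi} showed that all bifurcation currents have the same support in certain spaces of polynomial skew products, and Gauthier, Taflin and Vigny~\cite{GTV} constructed open subsets of the support of the bifurcation measure for endomorphisms of $\mathbb P^k$ (see also~\cite{gauthier-taflin}). We know of no earlier result on the supports of the higher bifurcation currents for automorphisms.

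\diamant

Fix integers $d_1,\ldots,d_k\geq 2$ and put $d=d_1\cdots d_k$. Let $\HH$ be the space of compositions $h_k\circ\cdots\circ h_1$, where $h_i(z,w)=(P_i(z)+a_iw,z)$, $a_i\in\C^*$, and $P_i$ is monic and centered of degree $d_i$. Its dimension is $d_1+\cdots+d_k$. Every polynomial automorphism of positive entropy is conjugate to such a composition~\cite{FM}. By a \emph{family} we mean a holomorphic map $\la\mapsto f_\la$ from a connected complex manifold $\La$ to $\HH$. Its bifurcation locus $\Bif$ is the set of parameters in every neighborhood of which some periodic point changes type.

We denote by $\TT\subset\La$ the closure of the set of parameters with a generic homoclinic tangency. The following facts are due to Dujardin~\cite[Thm A.1 and Cor. A.2]{degenerate}, in combination with~\cite{BHI} for the first one and~\cite{DL} for the second one.
\begin{itemize}
\item[(T1)] If $\La=\HH$, every map with a homoclinic tangency belongs to $\TT$. In a dissipative family, every parameter with a non-persistent homoclinic tangency belongs to $\TT$.
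\item[(T2)] In a moderately dissipative family, $\TT=\Bif$.
\end{itemize}

The relevant number of parameters is measured by the multipliers. The \emph{spectral functions} on $\HH$ are the Jacobian and, for every $n$, the elementary symmetric functions of the numbers $\tr Df^n(z)$, where $z$ ranges over the fixed points of $f^n$, counted with multiplicity. The \emph{rank} $r$ of a family is the maximum over $\la\in\La$ of the dimension of the subspace of $T^*_\la\La$ spanned by their differentials. By the multiplier rigidity theorem of Cantat and Dujardin~\cite[Thms A and B]{CD}, we have $r=\dim\La$ whenever $\La\to\HH$ has discrete fibers and either $k=1$ or the $a_i$ are constant. We will check that $r=\dim\La$ also holds for $\La=\HH$ (Proposition~\ref{prop:rank}).

A tangency has \emph{order} $h$ if the intersection multiplicity is $h+1$; this is a condition of codimension $h$. Several tangencies are \emph{independent} if the family unfolds all the corresponding conditions transversally (see \S\ref{subs:definitions}).

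\begin{mthmA}\label{thm:tangencies}
Let $(f_\la)_{\la\in\La}$ be a family of rank $r$, let $\lo\in\TT$ and let $p$ be a saddle periodic point of $f_\lo$.
\begin{enumerate}
\item If $h_1,\ldots,h_j$ are positive integers with $h_1+\cdots+h_j\leq r$, there are parameters arbitrarily close to $\lo$ at which the continuation of $p$ has $j$ independent homoclinic tangencies, of orders $h_1,\ldots,h_j$.
\item For any $w_1,\ldots,w_r\in\C^*$, there are parameters arbitrarily close to $\lo$ with $r$ distinct cycles such that $w_i$ is a multiplier of the $i^{\rm th}$ one.
\end{enumerate}
\end{mthmA}

There is no assumption on the Jacobian, and the family need not be algebraic or generic. The first assertion of the next corollary is Dujardin's prediction.

\begin{mcorA}\label{cor:tangencies}
Let $N=\dim\HH$. Let $f\in\HH$ have a homoclinic tangency, or belong to the bifurcation locus and be moderately dissipative. Then $f$ is a limit of maps in $\HH$ with $N$ independent quadratic homoclinic tangencies. It is also a limit of maps with a homoclinic tangency of order $N$, and of maps with $N$ non-hyperbolic cycles.
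\end{mcorA}

For instance, in the moderately dissipative quadratic H\'enon family, cubic tangencies are dense in the bifurcation locus, and so are maps with two semi-Siegel cycles of prescribed rotation numbers.

The local mechanisms in the proof come from real dynamics. The fact that a persistent tangency creates new ones when the modulus $\ln\abs u/\ln\abs s$ varies goes back to Gavrilov and Shilnikov~\cite{gavrilov-shilnikov}, and its use in the complex setting was suggested in~\cite{degenerate}. The idea of merging two tangencies to raise the order is from~\cite{GTS}. The difficulty in a prescribed family is to find a varying modulus on the analytic submanifold where the previous tangencies persist, about which nothing is known. We show by an algebraic specialization argument that \emph{every} family of positive rank has one (Proposition~\ref{prop:modulus}).

\diamant

Our second theorem concerns the positive Lyapunov exponent $\chi(\la)$ of the measure of maximal entropy of $f_\la$. This function is plurisubharmonic (psh) by Bedford and Smillie~\cite{BS3} and continuous by Dujardin~\cite{continuity}, so the powers of $\Tb=dd^c\chi$ are well defined.

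\begin{mthmB}\label{thm:measure}
In every family of rank $r\geq 2$ we have $\TT\subset\supp(\Tb^{\,r})$, while $\Tb^{\,r+1}=0$.
\end{mthmB}

\begin{mcorB}\label{cor:measure}
In every moderately dissipative family of rank $r\geq 2$,
\[
\Bif=\supp(\Tb)=\supp(\Tb^{\,2})=\cdots=\supp(\Tb^{\,r}).
\]
In particular, in the moderately dissipative part of $\HH$, the support of the bifurcation measure $\Tb^{\,\dim\HH}$ is the whole bifurcation locus.
\end{mcorB}

Moderate dissipativity is used only through (T2), and we do not address the validity of (T2) for other Jacobians. For all Jacobians, (T1) and Theorem~\ref{thm:measure} show that the support of the bifurcation measure of $\HH$ contains every map with a homoclinic tangency. Thus it contains every Newhouse domain, such as those of Buzzard~\cite{buzzard}.

In dimension one, the passage from transverse critical relations to the support of the bifurcation measure is due to Buff and Epstein~\cite{buff-epstein}. It rests on a decomposition of $\chi$ into psh functions, one for each critical point. No such decomposition is available here. The Bedford--Smillie formula~\cite{BS5} involves infinitely many critical points, which cannot be followed with the parameter, and the invariant manifolds of typical points do not persist either. Instead, we cut every orbit each time it passes through a small box near one of the $r$ tangencies. The contribution to $\chi$ of what remains is a psh function $\Phi$. We prove that $\chi-\Phi$ is, up to a small enough error, an explicit function with a strict local minimum. The comparison principle then prevents $(dd^c\chi)^r$ from vanishing. The error comes from the angles between stable and unstable directions at the cuts, and it is controlled by a large deviation estimate along holomorphic curves (Proposition~\ref{prop:tail}).

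\subsection*{Outline}
Section~\ref{sec:local} contains the local constructions. In Section~\ref{sec:multipliers} we study relations between multipliers and prove Theorem~\ref{thm:tangencies}. The large deviation estimate is established in Section~\ref{sec:expansion}, and Theorem~\ref{thm:measure} in Section~\ref{sec:measure}.

\subsection*{Notation and conventions}
The unit bidisk is $\B$. The multipliers of a saddle periodic point $p$ are $u_p$ and $s_p$, or simply $u$ and $s$, with $\abs s<1<\abs u$. They are functions of $\la$, whose values at $\lo$ are denoted by $u_0$ and $s_0$. We often omit $\la$ from the notation. We write $a\lesssim b$ for $a\leq Cb$, and normalize $dd^c$ by $dd^c\ln\abs t=\delta_0$. We use the following standard facts.
\begin{itemize}
\item[(F1)] The Green functions $G^\pm\geq 0$ are continuous and psh in $(\la,z)$, pluriharmonic where positive, and $G^\pm\circ f^{\pm1}=dG^\pm$. Put $K^\pm=\set{G^\pm=0}$ and $K=K^+\cap K^-$. The sets $K^-\cap\set{G^+\leq A}$ are compact, locally uniformly in $\la$. With $T^\pm=dd^cG^\pm$, the measure of maximal entropy is $\mu=T^+\wedge T^-$. It is ergodic, with exponents $\chi>0$ and $\ln\abs{\jac f}-\chi<0$, and its support is denoted by $J^*$ (see~\cite{BS1,BS3}).
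\item[(F2)] The map $f^n$ has $d^n$ fixed points with multiplicity, and all but $o(d^n)$ are saddles. These saddles equidistribute towards $\mu$, and the average of their positive exponents tends to $\chi$ (see~\cite{BLS2}).
\item[(F3)] For any saddles $p$ and $q$, $W^s(p)$ and $W^u(q)$ have transverse intersections (other than $p$ if $p=q$), and these belong to $J^*$ (see~\cite[\S 9]{BLS}).
\item[(F4)] If $D$ is a holomorphic disk and $\nu=dd^c(G^+|_D)$ is non-zero and compactly supported, then $f^k_*\nu/\nu(D)\to\mu$ (see~\cite[\S 1]{BS3}).
\item[(F5)] If the restriction of $G^+$ to $W^u(p)\setminus K^+$ has a critical point, then $W^u(p)\cap K^+$ has a compact component in $W^u(p)\simeq\C$ (see~\cite{BS6}). The same holds with stable and unstable objects exchanged.
\end{itemize}

\section{Local constructions near a tangency}\label{sec:local}

\subsection{Independent tangencies}\label{subs:definitions}
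Suppose that at $\lo$ the manifolds $W^u(q)$ and $W^s(p)$ of two saddles are tangent at some point. In suitable local coordinates, the two branches and their continuations are graphs over a variable $t$. Let $\varphi(\la,t)$ be the difference of these graphs. The tangency has order $h$ if $\varphi(\lo,\cdot)$ has a zero of multiplicity $h+1$ at the tangency point.

Tangencies of orders $h_1,\ldots,h_j$, with associated functions $\varphi_1,\ldots,\varphi_j$, are \emph{independent} if
\begin{equation}\label{eq:jets}
(\la,t_1,\ldots,t_j)\longmapsto\big(\fr_t^l\varphi_i(\la,t_i)\big)_{1\leq i\leq j,\ 0\leq l\leq h_i}
\end{equation}
is a submersion at the point under consideration. Equivalently, if $t_i(\la)$ is the solution of $\fr_t^{h_i}\varphi_i=0$, the \emph{unfolding functions} $\fr_t^l\varphi_i(\la,t_i(\la))$, $0\leq l<h_i$, have independent differentials at $\lo$. The tangencies then persist, with the same orders, along a submanifold of codimension $\sum h_i$. This notion depends neither on the coordinates nor on the points chosen on the orbits of tangency, and independent tangencies lie on distinct orbits. A quadratic tangency has a single unfolding function $\delta$, the critical value of $\varphi(\la,\cdot)$, and it is \emph{generic} if $d\delta\neq0$.

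We will repeatedly use the fact that a zero at which a holomorphic map is a submersion persists under uniformly small perturbations.

\subsection{Passing near a saddle}
We need the following form of the classical Shilnikov coordinates. No non-resonance condition is required.

\begin{lem}\label{lem:passage}
Let $p$ be a saddle fixed point of $f_\lo$. There are $\theta<1$ and coordinates $(x,y)\in\B$ centered at $p$, holomorphic in $\la$ near $\lo$, with $W^s_\loc(p)=\set{x=0}$, $W^u_\loc(p)=\set{y=0}$ and the following properties. For $(x,y)\in\B$ and $n\geq1$ there is a unique orbit segment $(x_j,y_j)_{0\leq j\leq n}$ in $\B$ with $x_n=x$ and $y_0=y$. It is holomorphic in $(\la,x,y)$, it satisfies $\abs{x_j}\leq\theta^{n-j}$ and $\abs{y_j}\leq\theta^j$, and
\[
x_0=u^{-n}\alpha_n(\la,x,y),\qquad y_n=s^n\beta_n(\la,x,y),
\]
where $\alpha_n\to x$ and $\beta_n\to y$ uniformly.
\end{lem}

\begin{proof}
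Straighten the local invariant manifolds and linearize $f$ on each of them. Then $f(x,y)=(ux(1+yg_1),sy(1+xg_2))$, with $g_1$ and $g_2$ small after rescaling. The existence and uniqueness of the segment, and the bounds on $x_j$ and $y_j$, are the usual graph transform statements, valid in any small enough bidisk whose axes are the invariant manifolds. We have
\[
x_n=u^nx_0\prod_{j<n}\big(1+y_jg_1(x_j,y_j)\big).
\]
For fixed $j$, $(x_j,y_j)\to(0,s^jy)$ as $n\to\infty$. By dominated convergence, the product converges uniformly to a non-vanishing function $a(\la,y)$ with $a(\la,0)=1$. Thus $u^nx_0\,a(\la,y)\to x$. Likewise $s^{-n}y_n\,b(\la,x)\to y$, for a non-vanishing function $b$ with $b(\la,0)=1$. It remains to take $(xa(\la,y),\,yb(\la,x))$ as new coordinates, shrink the bidisk and rescale.
\end{proof}

Here are two consequences. First, by Rouch\'e's theorem, as $n\to\infty$,
\begin{equation}\label{eq:passage}
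\begin{aligned}
f^n(x,y)&=(u^nx,0)+o(1)&&\text{on }\set{\abs{u^nx}\leq1/2},\\
f^{-n}(x,y)&=(0,s^{-n}y)+o(1)&&\text{on }\set{\abs{s^{-n}y}\leq1/2},
\end{aligned}
\end{equation}
and the intermediate iterates stay in $\B$. Next, by (F3), $W^s(p)$ contains a vertical graph in $\B$ disjoint from $\set{x=0}$. Pulling it back, we see that any branch of $W^s(p)$, written as the graph of a function $\gamma(\la,t)$, is approximated by branches of $W^s(p)$ which are the graphs of functions
\begin{equation}\label{eq:branches}
\gamma(\la,t)+u_p^{-n}\big(a(\la,t)+o(1)\big),\qquad\text{with } a\text{ non-vanishing}.
\end{equation}
The same holds for $W^u(p)$, with $s_p^n$ in place of $u_p^{-n}$. For a periodic point we apply all this to an iterate of $f$.

The saddles involved in a collection of tangencies can be changed at will.

\begin{lem}\label{lem:transfer}
Suppose that $f_\lo$ has $j$ independent tangencies, which persist along a submanifold $\Sigma$. Let $p_i,q_i$, $1\leq i\leq j$, be any saddles of $f_\lo$. Then, near $\lo$, $\Sigma$ is a $C^1$ limit of submanifolds along which there are independent tangencies of the same orders between $W^u(q_i)$ and $W^s(p_i)$.
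\end{lem}

\begin{proof}
By (F3) and the inclination lemma, the two branches forming the $i^{\rm th}$ tangency are limits of branches of $W^u(q_i)$ and $W^s(p_i)$ respectively, uniformly for $\la$ near $\lo$. So the corresponding maps~\eqref{eq:jets} converge to the original one.
\end{proof}

\subsection{New tangencies from a persistent one}

\begin{lem}\label{lem:secondary}
Consider a family in which a quadratic tangency between $W^u(q)$ and $W^s(p)$ persists, and $\ln\abs{u_p}/\ln\abs{s_q}$ is not constant. Then the parameters with a generic tangency between $W^u(q)$ and $W^s(p)$ are dense.
\end{lem}

\begin{proof}
Write $u=u_p$ and $s=s_q$. The ratio is real analytic, so its differential is non-zero on a dense set. Pick a parameter in this set. There is a holomorphic disk through it, with a coordinate $\la$ centered at this parameter, such that
\[
\kappa:=\frac{u'(0)}{u(0)}-\frac{\ln\abs{u(0)}}{\ln\abs{s(0)}}\,\frac{s'(0)}{s(0)}\neq0.
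\]
Let $m=m(n)$ be the integer part of $-n\ln\abs{u(0)}/\ln\abs{s(0)}$. Along a subsequence, $u(0)^ns(0)^m$ converges to some $\omega\in\C^*$. Then $(u^ns^m)(\zeta/n)\to\omega e^{\kappa\zeta}$, locally uniformly for $\zeta\in\C$.

The function $\varphi(\la,\cdot)$ of the persistent tangency has a double zero for every $\la$. By~\eqref{eq:branches}, there are branches of $W^u(q)$ and $W^s(p)$ whose difference is
\[
\varphi+s^m(b+o(1))-u^{-n}(a+o(1)),
\]
with $a$ and $b$ non-vanishing. This function of $t$ has a non-degenerate critical point near the double zero. Its critical value $\delta_n(\la)$ is the value of the perturbation at the double zero, up to $O(\abs s^{2m}+\abs u^{-2n})$. Therefore
\[
(u^n\delta_n)(\zeta/n)\longrightarrow b_0\,\omega e^{\kappa\zeta}-a_0,\qquad a_0b_0\neq0.
\]
The limit has a simple zero, so $\delta_n$ has a simple zero at distance $O(1/n)$ from the origin.
\end{proof}

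\subsection{Raising the order}

\begin{lem}\label{lem:merging}
Suppose that $f_\lo$ has a collection of independent homoclinic tangencies of $p$, among which one has order $h$ and another one has order $1$. Then there are parameters arbitrarily close to $\lo$ with a collection of independent homoclinic tangencies of $p$, in which these two are replaced by one tangency of order $h+1$ and the others persist.
\end{lem}

\begin{proof}
We may assume that $p$ is fixed. Restrict the family to a submanifold of dimension $h+1$ along which the other tangencies persist, and on which the unfolding functions of our two tangencies are coordinates. It is enough to find there a tangency of order $h+1$ for which~\eqref{eq:jets} is a submersion.

We use the coordinates of Lemma~\ref{lem:passage}. Move the first tangency along its orbit to $W^s_\loc(p)$, where the unstable branch is $x=\varphi(\la,y)$. Move the second one to $W^u_\loc(p)$, where the stable branch is $y=\psi(\la,x)$. At $\lo$ we have $\varphi\sim k_1(y-y^*)^{h+1}$ and $\psi\sim k_2(x-x^*)^2$, with $k_1k_2\neq0$. Parameterize the orbit segments of length $n$ by $(x,y)=(x_n,y_0)$. The unstable branch and the $n^{\rm th}$ preimage of the stable branch are then the zero sets of
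\[
\varphi_n=\varphi(\la,y)-u^{-n}\alpha_n(\la,x,y)\quad\text{and}\quad\psi_n=\psi(\la,x)-s^n\beta_n(\la,x,y).
\]
By the implicit function theorem there is a point $(\xi_n(\la),\eta_n(\la))$ near $(x^*,y^*)$ at which $\fr_y^h\varphi_n=\fr_x\psi_n=0$. Let $\delta_{n,l}(\la)$, for $l<h$, be the value of $\fr_y^l\varphi_n/l!$ at this point, and let $\delta_{n,h}(\la)$ be that of $\psi_n$. Up to constant factors, these functions converge exponentially fast to the unfolding functions. So they are coordinates on a fixed neighborhood of $\lo$, centered at a parameter exponentially close to $\lo$.

Choose non-zero $\e_1,\e_2$ with $k_1\e_2^{h+1}=u_0^{-n}\e_1$ and $k_2\e_1^2=s_0^n\e_2$. Both are exponentially small in $n$. Introduce new variables $(X,Y)$ and new parameters $(a_0,\ldots,a_{h-1},c)$ by
\[
x=\xi_n+\e_1X,\quad y=\eta_n+\e_2Y,\quad\delta_{n,l}=k_1\e_2^{h+1-l}a_l,\quad\delta_{n,h}=k_2\e_1^2c.
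\]
For bounded $(a,c)$ the parameter $\la$ is exponentially close to $\lo$, so $u^n/u_0^n$ and $s^n/s_0^n$ tend to $1$. Expand $\varphi_n(\la,\xi_n,y)$ in powers of $y-\eta_n$, and note that
\[
\varphi_n(\la,x,y)-\varphi_n(\la,\xi_n,y)=-u^{-n}\e_1X(1+o(1))
\]
because $\fr_x\alpha_n\to1$. Treating $\psi_n$ in the same way, we obtain the locally uniform limits
\[
\frac{\varphi_n}{k_1\e_2^{h+1}}\to P_a(Y)-X,\qquad\frac{\psi_n}{k_2\e_1^2}\to X^2+c-Y,\qquad\text{where }P_a(Y)=Y^{h+1}+\sum_{l<h}a_lY^l.
\]

It remains to find the required tangency for the limit curves $X=P_a(Y)$ and $X=\rho(Z)$, where $Z=Y-c$ and $\rho$ is a local branch of the square root. The equations are $P_a^{(l)}(Y)=\rho^{(l)}(Z)$ for $l=h+1,h,\ldots,0$. They are triangular in the unknowns $(Z,Y,a_{h-1},\ldots,a_0)$. The first one, $(h+1)!=\rho^{(h+1)}(Z)$, has a solution $Z\neq0$ for a suitable branch, and this solution is simple since $\rho^{(h+2)}$ does not vanish. The second one is $(h+1)!\,Y=\rho^{(h)}(Z)$, and each of the remaining ones determines $l!\,a_l$ from the preceding unknowns. So the system has a non-degenerate solution. The order of tangency is exactly $h+1$ because $P_a^{(h+2)}=0\neq\rho^{(h+2)}(Z)$.
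\end{proof}

\subsection{Cycles with prescribed multipliers}

\begin{lem}\label{lem:cycles}
Suppose that $f_\lo$ has $j$ independent quadratic homoclinic tangencies of $p$, and let $w_1,\ldots,w_j\in\C^*$. Then $\lo$ is a limit of parameters with $j$ distinct cycles having $w_1,\ldots,w_j$ as respective multipliers.
\end{lem}

\begin{proof}
We pass to an iterate fixing $p$. For the $i^{\rm th}$ tangency, choose an iterate $g=(g_1,g_2)=f^\ell$ which sends a point of its orbit in $W^u_\loc(p)$ to a point in $W^s_\loc(p)$. Let $I_n(x,y)=(u^{-n}\alpha_n,y)$ and $E_n(x,y)=(x,s^n\beta_n)$ be the endpoints of the segment of Lemma~\ref{lem:passage}. The point $I_n(x,y)$ is fixed by $f^{n+\ell}$, with $w_i$ as an eigenvalue, if and only if
\[
g\circ E_n-I_n=0\quad\text{and}\quad\det\big(D(g\circ E_n)-w_iDI_n\big)=0.
\]
As $n\to\infty$, these equations converge to $g_1(x,0)=0$, $g_2(x,0)=y$ and $w_i\,\fr_xg_1(x,0)=0$. By independence, the $j$ limit systems together define a submersion, so the $j$ systems have a common solution for large $n$. The $i^{\rm th}$ cycle follows the $i^{\rm th}$ homoclinic orbit exactly once. Hence the cycles are distinct, and $w_i$ is a multiplier for the exact period.
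\end{proof}

\section{Relations between multipliers}\label{sec:multipliers}

\subsection{The rank of the full family}

\begin{prop}\label{prop:rank}
The rank of $\HH$ is $\dim\HH$.
\end{prop}

\begin{proof}
Let $\overline\HH$ be the affine space obtained by allowing the $a_i$ to vanish. Extend $(P_i,a_i)$ periodically in $i$. The fixed points of $f^n$ are the solutions of
\[
x_{i+1}=P_i(x_i)+a_ix_{i-1},\qquad i\in\Z/kn\Z.
\]
Since the $P_i$ are monic, this system is finite and flat over $\overline\HH$, so the spectral functions are polynomials on $\overline\HH$. By Noetherianity and the semicontinuity of fiber dimension, it is enough to show that their common level sets in $\set{\jac=0}$ are finite.

If $\jac=0$ then some $a_i$ vanishes, say $a_1$ after a cyclic permutation. Starting from $x_1=t$, the recurrence defines monic centered polynomials $x_i(t)$, of degree $D_i=d_1\cdots d_{i-1}$. The traces of $f$ are the multipliers of the polynomial $Q=x_{k+1}$. By McMullen's theorem~\cite{mcmullen} they determine $Q$ up to finitely many choices. Now $\deg(x_{i+1}-x_i^{d_i})<(d_i-1)D_i$, so $x_i$ is the polynomial part of the expansion of $x_{i+1}^{1/d_i}$ at infinity. Hence $Q$ determines all the $x_i$. It then determines $P_1=x_2$, and also $P_i$ and $a_i$ for $i\geq2$, because $1,x_{i-1},x_i,x_i^2,\ldots$ have distinct degrees.
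\end{proof}

\subsection{Existence of a varying modulus}

\begin{prop}\label{prop:modulus}
Let $(f_\la)_{\la\in\La}$ be a family of positive rank and let $\lo\in\La$. Then there are saddles $p$ and $q$ of $f_\lo$ such that the germ of $\ln\abs{u_p}/\ln\abs{s_q}$ at $\lo$ is not constant.
\end{prop}

\begin{proof}
Assume that all these ratios are constant. Let $\mathcal M$ be the set of germs at $\lo$ of the stable and unstable multipliers of the saddles of $f_\lo$, and let $\phi$ be a logarithm of one of them. For every $m\in\mathcal M$, $\ln\abs m$ is a constant multiple of $\operatorname{Re}\phi$. Thus
\begin{equation}\label{eq:resonance}
m=c_me^{b_m\phi},\qquad\text{with }b_m\in\R\text{ and }\abs{c_m}=1.
\end{equation}

\medskip
\noindent{\bf Case 1:} $\phi$ is not constant. We will construct a map in $\HH$ with too few saddles.

The elements of $\mathcal M$ are algebraic over the field generated by the coefficients of $f_\la$. So there is a finite maximal subset $\set{m_1,\ldots,m_l}\subset\mathcal M$ which is algebraically independent over $\C$. Any other $m\in\mathcal M$ satisfies a non-trivial polynomial relation with $m_1,\ldots,m_l$. By~\eqref{eq:resonance}, every monomial in these germs is of the form $ce^{b\phi}$, with $\abs c=1$ and $b\in\R$. The functions $e^{b\phi}$ are linearly independent, so two distinct monomials of the relation have the same exponent $b$. Taking their quotient, we get
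\begin{equation}\label{eq:monomial}
m^{e}=c\,m_1^{e_1}\cdots m_l^{e_l},\qquad\abs c=1,\quad e,e_i\in\Z,
\end{equation}
and $e\neq0$ since the $m_i$ are algebraically independent.

Let $\mathcal A$ be the $\C$-algebra of germs generated by the coefficients of the factors of $f_\la$, the $1/a_i$, the coordinates of all saddles, the $m^{\pm1}$ for $m\in\mathcal M$ and, for each pair of distinct saddles, the inverse of a difference of coordinates which does not vanish at $\lo$. It is an increasing union of finitely generated domains $\mathcal A_n\supset\C[m_1,\ldots,m_l]$. Each map $\operatorname{Spec}\mathcal A_n\to\C^l$ is dominant, so its image contains the complement of an algebraic hypersurface. Countably many hypersurfaces cannot cover the unit torus. Hence there are $\omega_1,\ldots,\omega_l$ of modulus $1$ such that the $m_i-\omega_i$ generate a proper ideal in every $\mathcal A_n$, and therefore in $\mathcal A$. The quotient of $\mathcal A$ by a maximal ideal containing it is a field of at most countable dimension over $\C$, so it is $\C$.

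This gives a homomorphism $\mathcal A\to\C$ sending $m_i$ to $\omega_i$. It sends $f_\la$ to a map $g\in\HH$, and the saddles of $f_\lo$ fixed by $f_\lo^n$ to distinct fixed points of $g^n$. By~\eqref{eq:monomial}, all multipliers of these points have modulus $1$. Thus $g^n$ has $d^n-o(d^n)$ fixed points which are not saddles, contradicting (F2) for $g$.

\medskip
\noindent{\bf Case 2:} $\phi$ is constant. Then all elements of $\mathcal M$ are constant, and so is the Jacobian.

Let $V\subset\HH$ be the Zariski closure of the family. It is irreducible, the Jacobian is constant on it, and some spectral function is not. Take an irreducible curve in $V$ on which this function is non-constant. There is a smooth connected affine curve $V'$, finite over it, along which a fixed point $q$ of some iterate $g^n$ can be followed and has non-constant trace. Here $g$ denotes the map associated with a point of $V'$. The trace omits only finitely many values. So we can find a simply connected domain $U\subset V'$ containing a parameter $\la_1$ at which $q$ is a saddle, as well as an arc along which the two eigenvalues of $Dg^n(q)$ have the same modulus.

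For every $\ell$, the polynomial $\prod_{z\in\Fix(g^\ell)}(X-\tr Dg^\ell(z))$ is divisible by $\prod_p(X-\tr Df_\lo^\ell(p))$, where $p$ ranges over the saddles fixed by $f_\lo^\ell$. Indeed this is true for $g=f_\la$ with $\la$ near $\lo$, hence on $V$. Consequently, the components of the fixed point curve of $g^\ell$ along which the multipliers are constant and of saddle type have total degree $d^\ell-o(d^\ell)$ over $V'$. These components are unramified, so over $U$ they are unions of graphs. By (F2), the values of all these graphs at $\la_1$ are dense in $J^*_{\la_1}$.

By (F3) and Montel's theorem, some limit $\gamma$ of these graphs passes at $\la_1$ through a homoclinic point of $q$, distinct from $q$. Since $\gamma(\la)\in K_\la$, the maps
\[
\la\longmapsto g_\la^{nj}(\gamma(\la))-q(\la),\qquad j\in\Z,
\]
are locally uniformly bounded in $U$. They tend to $0$ at $\la_1$ as $\abs j\to\infty$. By equicontinuity they are uniformly small for $\la$ near $\la_1$ and large $\abs j$. The corresponding points then lie in the local stable or unstable manifold of $q(\la)$, so these maps decay exponentially in $\abs j$, uniformly near $\la_1$. By the two constants theorem they decay exponentially at every point of $U$. Therefore, wherever $\gamma(\la)\neq q(\la)$, the point $q(\la)$ has both a contracting and an expanding eigenvalue. Since $\gamma\neq q$ outside a discrete set, this contradicts the existence of the arc.
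\end{proof}

\subsection{Proof of Theorem~\ref{thm:tangencies}}
The saddle $p$ persists near $\lo$, so we are free to move $\lo$ slightly finitely many times. We may assume that $r\geq1$ and that $f_\lo$ has a generic tangency, with unfolding function $\delta$.

The differentials of the spectral functions span a space of dimension $r$ outside a proper analytic subset of $\La$. Replacing the stable branch by those of~\eqref{eq:branches}, we obtain hypersurfaces of generic tangencies which converge to $\set{\delta=0}$ and are disjoint from it. They cannot all lie in a proper analytic subset. So, after moving $\lo$ and shrinking $\La$, we may assume that the dimension is $r$ everywhere.

Suppose that $f_\lo$ has $j$ independent quadratic tangencies, with $1\leq j<r$, which persist along $\Sigma$. The family restricted to $\Sigma$ has rank at least $r-j>0$. By Proposition~\ref{prop:modulus} there are saddles $p',q'$ such that $\ln\abs{u_{p'}}/\ln\abs{s_{q'}}$ is not constant on $\Sigma$ near $\lo$. By Lemma~\ref{lem:transfer}, $\Sigma$ is approximated by submanifolds $\Sigma'$ carrying $j$ independent quadratic tangencies between $W^u(q')$ and $W^s(p')$. If $\Sigma'$ is close enough to $\Sigma$, the ratio is not constant on $\Sigma'$. Lemma~\ref{lem:secondary} then gives a parameter in $\Sigma'$, close to $\lo$, with a further tangency which is generic within $\Sigma'$. These $j+1$ tangencies are independent in $\La$.

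By induction we obtain $r$ independent quadratic tangencies, and by Lemma~\ref{lem:transfer} we can make them all homoclinic to $p$. Assertion (1) follows by keeping $h_1+\cdots+h_j$ of them and applying Lemma~\ref{lem:merging} repeatedly. Assertion (2) follows from Lemma~\ref{lem:cycles}.\qed

\medskip
Corollary~\ref{cor:tangencies} follows from Theorem~\ref{thm:tangencies}, Proposition~\ref{prop:rank}, (T1) and (T2).

\section{Expansion along holomorphic curves}\label{sec:expansion}

The bounded part of a curve in $K^-$ has its area multiplied by about $d^j$ under $f^j$. So one expects the squared derivative along the curve to be at least of order $d^j$ at most points of $K^+$. We need a version of this which is uniform in the curve. As in the work of Dinh and Sibony (see e.g.~\cite{DS}), we pass from area to the measure $dd^cG^+$ by testing against a difference of subharmonic functions of controlled mass. We write $dA$ for Lebesgue measure in $\C$.

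\begin{prop}\label{prop:tail}
Let $f\in\HH$ and $A,C_0>0$. There are $C,\kappa>0$, locally uniform in $f$, with the following property. Let $S$ be a finite disjoint union of simply connected plane domains, and let $\gamma:S\to K^-$ be a holomorphic immersion such that $g=G^+\circ\gamma$ is a proper map from $S$ to $[0,4A)$. Let $\nu=dd^cg$ and $M=\nu(S)$. Let $\iota:S\to\C^2$ be holomorphic, with $\int_S\norm{\iota'}^2dA\leq C_0M$. Then for all $j\geq0$ and $0<\eta\leq1$,
\[
\nu\set{\norm{(f^j\circ\gamma)'}^2<\eta\,d^j\norm{\iota'}^2}\leq C\eta^\kappa M.
\]
\end{prop}

\begin{proof}
Put $\gamma_j=f^j\circ\gamma$ and $g_j=G^+\circ\gamma_j=d^jg$. On $\set{g_j<4A}$, the maps $\gamma_0,\ldots,\gamma_j$ take values in the compact set $K^-\cap\set{G^+\leq4A}$. Let $L\geq2$ be a bound for $\norm{Df}$ on this set. For $0<c<4A$ the set $\set{g_j<c}$ is relatively compact in $S$, and its components are simply connected by the maximum principle.

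\medskip
\noindent{\bf Step 1:} area. The function $(3A-g_j)^+=\max(g_j,3A)-g_j$ has compact support, so its Laplacian is the difference of two positive measures of mass $d^jM$. Integrating it against $dd^c\norm{\gamma_j}^2$ and using Stokes' theorem gives
\begin{equation}\label{eq:area}
\int_{\set{g_j<2A}}\norm{\gamma_j'}^2dA\lesssim d^jM.
\end{equation}

\medskip
\noindent{\bf Step 2:} curvature. We claim that if $v:S\to\C^l$ is holomorphic and $\norm{v'}\geq\norm{\gamma_j'}$, then
\begin{equation}\label{eq:curvature}
\int_{\set{g_j\leq A}}dd^c\ln\norm{v'}\lesssim\int_{\set{g_j<2A}}\norm{v'}^2dA.
\end{equation}
On $\set{A<g_j<2A}$ the function $\fr_tg_j$ is holomorphic and $\abs{\fr_tg_j}\lesssim\norm{\gamma_j'}$. So $w=\ln(\norm{v'}/\abs{\fr_tg_j})$ is uniformly bounded from below there, and $\abs w\lesssim e^{2w}$. If $c\in(A,2A)$ is a regular value, $\set{g_j<c}$ is a finite union of smooth Jordan domains. The gradient of $g_j$ is an outward normal to each of them, so $\fr_tg_j$ has winding number $-1$ along each boundary curve. Hence
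\[
\int_{\set{g_j<c}}dd^c\ln\norm{v'}=\int_{\set{g_j=c}}d^cw+\int_{\set{g_j=c}}d^c\ln\abs{\fr_tg_j}\leq\int_{\set{g_j=c}}d^cw.
\]
Fix a smooth function $\vartheta$ decreasing from $1$ to $0$, with $\vartheta'$ compactly supported in $(A,2A)$. Multiply the inequality by $-\vartheta'(c)$ and integrate in $c$. As $w$ has only logarithmic singularities, we may integrate by parts, and the left hand side of~\eqref{eq:curvature} is at most
\[
-\int d(\vartheta\circ g_j)\wedge d^cw=\int w\,\vartheta''(g_j)\,dg_j\wedge d^cg_j\lesssim\int_{\set{A<g_j<2A}}e^{2w}\abs{\fr_tg_j}^2dA.
\]
This proves~\eqref{eq:curvature}.

\medskip
\noindent{\bf Step 3:} conclusion. Consider the smooth non-negative function
\[
H=\ln\big(\norm{\gamma_j'}^2+\eta d^j\norm{\iota'}^2\big)-\ln\norm{\gamma_j'}^2.
\]
It is at least $\ln2$ on the set to be estimated, and $H\norm{\gamma_j'}^2\leq\eta d^j\norm{\iota'}^2$. Apply~\eqref{eq:curvature} to $v=\gamma_j$ and to $v=(\gamma_j,(\eta d^j)^{1/2}\iota)$. By~\eqref{eq:area} and the assumption on $\iota$, the mass of $\abs{dd^cH}$ on $\set{g_j\leq A}$ is $O(d^jM)$.

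Fix a smooth convex non-decreasing function $\sigma$ on $[0,\infty)$ which is constant near $0$ and equal to the identity on $[A,\infty)$. Then $\sigma\circ G^+$ is smooth and psh. For $i\geq0$ let $\tilde g=d^{-i-j}\sigma\circ g_{i+j}$. Both $g-\tilde g$ and $dd^c\tilde g$ are supported in $\set{g_{i+j}\leq A}\subset\set{g_j\leq A}$, and
\[
\abs{g-\tilde g}\lesssim d^{-i-j},\qquad dd^c\tilde g\lesssim d^{-i-j}\norm{\gamma_{i+j}'}^2dA\leq d^{-j}L^{2i}\norm{\gamma_j'}^2dA
\]
on this set. Therefore
\[
\int H\,d\nu=\int(g-\tilde g)\,dd^cH+\int H\,dd^c\tilde g\lesssim(d^{-i}+L^{2i}\eta)M.
\]
We conclude by taking for $i$ the largest integer such that $L^{2i}\leq\eta^{-1/2}$.
\end{proof}

\section{The support of the bifurcation currents}\label{sec:measure}

\subsection{Reduction of Theorem~\ref{thm:measure} to Proposition~\ref{prop:main}}
Near a parameter where the differentials of the spectral functions span a space of dimension $r$, all these functions factor through a submersion to $\C^r$. By (F2) the same is true of $\chi$, so $\Tb^{\,r+1}$ vanishes there. The other parameters form a proper analytic set, which carries no mass because $\chi$ is continuous. Thus $\Tb^{\,r+1}=0$.

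For the inclusion $\TT\subset\supp(\Tb^{\,r})$ we will use the following open condition on a map with a saddle $p$.
\begin{itemize}
\item[(D)] \emph{There are smooth Jordan domains $D^u\subset W^u(p)$ and $D^s\subset W^s(p)$, meeting $K^+$ and $K^-$ respectively, such that $\fr D^u\cap K^+=\fr D^s\cap K^-=\emptyset$.}
\end{itemize}

\begin{lem}\label{lem:disconnect}
If $r\geq2$, every $\lo\in\TT$ is a limit of parameters at which some saddle satisfies {\rm(D)} and has $r$ independent quadratic homoclinic tangencies.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:tangencies} we may assume that a saddle $p$ has two independent quadratic homoclinic tangencies at $\lo$, with unfolding functions $\delta_1$ and $\delta_2$. For the following construction we pass to an iterate fixing $p$. Move the first tangency to $W^s_\loc(p)$. In the coordinates of Lemma~\ref{lem:passage}, its unstable branch has a parameter $t$ such that $x=\delta_1+t^2$ along it. Choose $x^*$ with $\abs{x^*}<1/4$ and $G^+_\lo(x^*,0)>0$. Choose $\la_n$ at distance $O(\abs{u_0}^{-n})$ from $\lo$ with $\delta_1(\la_n)=u_0^{-n}x^*$ and $\delta_2(\la_n)=0$.

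Put $t=u_0^{-n/2}X$. By~\eqref{eq:passage}, the image of the branch under $f_{\la_n}^n$ converges, for small $X$, to $X\mapsto(x^*+X^2,0)$. The non-constant harmonic function $G^+_\lo(x^*+X^2,0)$ has a critical point at $0$. By Hurwitz' theorem, for large $n$, $G^+_{\la_n}$ has a critical point on $W^u(p)\setminus K^+$. By (F5), $W^u(p)\cap K^+$ has a compact component, which can be surrounded by a Jordan curve disjoint from $K^+$. So $D^u$ exists on a neighborhood of $\la_n$, and $\la_n\in\TT$ because the second tangency has persisted. In this neighborhood we repeat the argument with $f^{-1}$ to obtain $D^s$, and finally we apply Theorem~\ref{thm:tangencies} once more.
\end{proof}

\begin{prop}\label{prop:main}
Suppose that $\dim\La=r$ and that, at $\lo$, a saddle $p$ satisfies {\rm(D)} and has $r$ independent quadratic homoclinic tangencies. Then $\lo$ belongs to the support of $(dd^c\chi)^r$.
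\end{prop}

This implies Theorem~\ref{thm:measure}. Indeed, at a parameter given by Lemma~\ref{lem:disconnect}, apply the proposition to an $r$-dimensional slice on which the unfolding functions are coordinates. Since $\chi$ is continuous, its Monge--Amp\`ere measures on the parallel slices vary continuously. So any neighborhood of the parameter has positive mass in all nearby slices, hence positive mass for $\Tb^{\,r}$.

Corollary~\ref{cor:measure} follows as well. Where no periodic point changes type, (F2) expresses $\chi$ as a bounded limit of pluriharmonic functions. Hence
\[
\TT\subset\supp(\Tb^{\,r})\subset\cdots\subset\supp(\Tb)\subset\Bif,
\]
and we conclude by (T2).

\subsection{Proof of Proposition~\ref{prop:main}, part I: cutting the orbits}\label{subs:cutting}
Passing to an iterate multiplies $\chi$ by a constant, and passing to the inverse changes it by the pluriharmonic function $\ln\abs{\jac f}$. As (F1)--(F4) and Proposition~\ref{prop:tail} hold equally for inverses, we may assume that $p$ is fixed and that $\abs{\jac f_\la}\leq5/4$ near $\lo$.

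We work in the coordinates of Lemma~\ref{lem:passage}. After iteration, $D^u$ and $D^s$ are relatively compact in the disks of radius $1/4$ of the two axes. We regard them as fixed plane domains. Fix $A>0$ such that, for $\la$ near $\lo$, $G^+>4A$ on a fixed neighborhood of $\fr D^u\times\set0$ and $G^->0$ on a fixed neighborhood of $\set0\times\fr D^s$. Put
\[
M^u=\int_{\fr D^u\times\set0}d^cG^+,\qquad M^s=\int_{\set0\times\fr D^s}d^cG^-.
\]
These numbers are positive, because $G^+$ and $G^-$ are not harmonic on $D^u$ and $D^s$. They do not depend on $\la$, since they are periods of closed forms.

Let $z_i=(0,y_i)$, $1\leq i\leq r$, be points of the orbits of tangency. Choose $\ell$ such that all the $f_\lo^{-\ell}(z_i)$ lie in $W^u_\loc(p)$. Near $z_i$, the function $b=s^\ell\cdot(y\circ f^{-\ell})$ is a defining function of the unstable branch. Complete it to local coordinates $(t,b)$, holomorphic in $\la$, such that
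\[
x=\delta_i(\la)+t^2+O(b).
\]
The unfolding functions $\delta_1,\ldots,\delta_r$ are coordinates on $\La$ centered at $\lo$.

Fix an integer $k_0\geq4$ such that $\abs{s_0}^{k_0}<\abs{u_0}^{-1}$ and $(6/5)^{k_0/2}\geq\abs{u_0}$. Let $R\geq2$, let $n$ be large depending on $R$, and put $m=k_0n$. \emph{Unless otherwise stated, constants are independent of $R$ and $n$.} Rescale by
\[
\delta_i=u_0^{-n}c_i,\qquad t=u_0^{-n/2}X,\qquad b=u_0^{-n}Y,
\]
and let $\la$ range over the polydisk $\Delta=\set{\max\abs{c_i}\leq R}$. Its size is exponentially small in $n$, so $u^n/u_0^n$ and $s^m/s_0^m$ tend to $1$ on it. For bounded $(X,Y)$ we have $u^nx=c_i+X^2+b_iY+o(1)$, where $b_i$ is a constant. Thus~\eqref{eq:passage} gives
\begin{equation}\label{eq:fold}
\begin{aligned}
f^n&=(c_i+X^2+b_iY,\,0)+o(1)&&\text{where }\abs{u^nx}\leq1/2,\\
f^{-m}&=(0,\,s^{-m}b)+o(1)&&\text{where }\abs{s^{-m}b}\leq1/2.
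\end{aligned}
\end{equation}
Near $z_i$, define
\begin{align*}
\mathcal B_i&=\set{\abs X<2\sqrt R,\ \ \abs{s^{-m}b}<1/2,\ \ y\circ f^{-m}\in D^s},\\
\mathcal V_i&=\mathcal B_i\cap\set{\abs{u^nx}<1/2,\ \ x\circ f^n\in D^u},
\end{align*}
and let $Q_i=\mathcal V_i\cap K$ and $Q=\bigcup Q_i$. By~\eqref{eq:fold}, the map $(X,y\circ f^{-m})$ identifies $\mathcal B_i$ with the bidisk $D(0,2\sqrt R)\times D^s$. By the choice of $k_0$, $\sup_{\mathcal B_i}\abs Y\to0$ as $n\to\infty$. In particular $\abs{c_i+X^2}<1$ on $\mathcal V_i$.

On $\mathcal B_i$ we use the norm $\norm v_*=\norm{(dX(v),dY(v))}$. It satisfies
\begin{equation}\label{eq:norms}
\norm v\lesssim\norm v_*\lesssim\abs{u_0}^n\norm v.
\end{equation}
By~\eqref{eq:fold} and the Cauchy estimates there is a constant $C_1$ such that, on $\mathcal V_i$,
\begin{equation}\label{eq:Ni}
\norm{Df^n(v)}\leq N_i\norm v_*,\qquad\text{where }N_i=C_1\sqrt{1+\abs{c_i}}.
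\end{equation}

\begin{lem}\label{lem:boxes}
For large $n$ the following holds.
\begin{enumerate}
\item At every point of $\fr\mathcal V_i$, either $G^+\circ f^n>4A$ or $G^->0$. In particular $\set{(\la,z):z\in Q_i}$ is open and closed in $\widehat K=\set{(\la,z):\la\in\Delta,\ z\in K_\la}$.
\item If $\Gamma$ is a horizontal curve of degree $D$ in $\mathcal B_i$, then $T^+\wedge[\Gamma]$ has mass $2Dd^{-n}M^u$ in $\mathcal V_i$. Moreover $\mu(Q_i)=\e_n:=2d^{-n-m}M^uM^s$.
\item The first return time $\tau$ to $Q$ satisfies $\tau-n\geq k_0n/2$.
\end{enumerate}
\end{lem}

\begin{proof}
On the closure of $\mathcal V_i$, the inequalities on $\abs X$, $\abs{s^{-m}b}$ and $\abs{u^nx}$ remain strict. So at a boundary point either $x\circ f^n\in\fr D^u$ or $y\circ f^{-m}\in\fr D^s$. Assertion (1) follows from~\eqref{eq:fold}.

For the same reason, in the bidisk $\mathcal B_i$ the current $T^-$ is horizontal, and the restriction of $T^+$ to $\mathcal V_i$ is closed and vertical. The map $f^{-m}$ sends the boundary of a vertical slice to a loop close to $\set0\times\fr D^s$. By Stokes' theorem, $T^-$ has slice mass $d^{-m}M^s$. Likewise, $f^n$ sends the boundary of a horizontal slice of $\mathcal V_i$ to a cycle near $\fr D^u\times\set0$ which covers it twice, so $T^+|_{\mathcal V_i}$ has slice mass $2d^{-n}M^u$. The mass of the intersection of a horizontal and a vertical positive closed current is the product of their slice masses (see~\cite{henonlike,DS}). This proves (2).

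Finally, let $z\in Q_i$. For $1\leq j\leq\ell$, the point $f^{-j}(z)$ is close to $f_\lo^{-j}(z_i)$, which is none of $z_1,\ldots,z_r$. For $\ell\leq j\leq m$ it lies in $\B$ and satisfies $\abs y\leq\theta^{m-j}$, whereas $\abs y$ is bounded from below on $Q$. Hence $\tau\geq m-O(1)$, which gives (3).
\end{proof}

For a point $z\in Q$ which returns to $Q$, let $F(z)=Df^{\tau(z)-n}(f^n(z))$. This is the derivative along the part of the return orbit that follows the first $n$ steps. Let $\norm{F(z)}$ be its operator norm from $\norm\cdot$ to $\norm\cdot_*$, and define
\[
\Phi(\la)=\int_Q\ln\norm F\,d\mu_\la.
\]

\begin{lem}\label{lem:psh}
The function $\Phi$ is continuous on $\Delta$ and psh in its interior.
\end{lem}

\begin{proof}
The positive closed current $\widehat T=dd^cG^+\wedge dd^cG^-$, in the variables $(\la,z)$, is supported in $\widehat K$. Its slices are the measures $\mu_\la$, which vary continuously. By Lemma~\ref{lem:boxes}, the set $\widehat Q_k=\set{(\la,z):z\in Q,\ \tau(z)=k}$ is open and closed in $\widehat K$. So $\widehat T|_{\widehat Q_k}$ is closed, and its support is proper over $\Delta$. In particular the mass $\mu_\la(Q\cap\set{\tau=k})$ does not depend on $\la$.

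In a neighborhood of $\widehat Q_k$, the function $\ln\norm F$ is the logarithm of the norm of an invertible matrix depending holomorphically on $(\la,z)$, so it is continuous and psh. Thus $dd^c(\ln\norm F\,\widehat T|_{\widehat Q_k})\geq0$. Pushing forward to $\Delta$, we see that $\la\mapsto\int_{\set{\tau=k}}\ln\norm F\,d\mu_\la$ is continuous and psh. The sum over $k$ converges uniformly, because $\abs{\ln\norm F}\leq C(n)k$ on $\widehat Q_k$ and $\int_Q\tau\,d\mu=1$ by Kac's formula.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}, part II: the comparison}
We now show that, for a constant $C$ independent of $R$ and $n$,
\begin{equation}\label{eq:comparison}
\Big|\chi-\Phi-\frac{\e_n}2\sum_{i=1}^r\ln(1+\abs{c_i})\Big|\leq C\e_n\quad\text{on }\Delta.
\end{equation}
Fix $\la\in\Delta$. Let $E^u$ and $E^s$ be the Oseledets directions of $\mu$, and for $z\in Q$ let $e(z)\in E^u(z)$ satisfy $\norm{e(z)}_*=1$. Changing the norm on $Q$ modifies the induced cocycle by a bounded coboundary, so by ergodicity
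\begin{equation}\label{eq:kac}
\chi=\int_Q\ln\norm{Df^\tau(e)}_*\,d\mu.
\end{equation}
By~\eqref{eq:Ni}, $\norm{Df^\tau(e)}_*\leq N_i\norm F$ on $Q_i$. This gives the upper bound for $\chi$ in~\eqref{eq:comparison}. For the lower bound, define on $Q_i$
\[
\xi_j=Df^{n+j}(e)\qquad\text{and}\qquad\Theta=\sum_{j\geq0}\Big(\frac32\Big)^j\frac{N_i^2}{\norm{\xi_j}^2}\geq1.
\]

\begin{lem}\label{lem:linear}
On $Q_i$ we have $N_i\norm F\lesssim\Theta^{3/2}\norm{Df^\tau(e)}_*$.
\end{lem}

\begin{proof}
Put $k=\tau-n$ and $J=\abs{\jac f}\leq5/4$, so that $F(\xi_0)=\xi_k=Df^\tau(e)$. Let $v$ be a unit vector orthogonal to $\xi_0$, and write $Df^j(v)=\rho_j\xi_j+v_j$ with $v_j\perp\xi_j$. Then $\norm{v_j}=J^j\norm{\xi_0}/\norm{\xi_j}$. Since $Df^{\pm1}$ is bounded on $K$,
\[
\abs{\rho_{j+1}-\rho_j}\leq\frac{\norm{Df(v_j)}}{\norm{\xi_{j+1}}}\lesssim\frac{J^j\norm{\xi_0}}{\norm{\xi_j}^2}.
\]
As $\rho_0=0$ and $\norm{\xi_0}\leq N_i$, we get $\abs{\rho_k}\lesssim\Theta/\norm{\xi_0}$. By Lemma~\ref{lem:boxes} and the choice of $k_0$, we have $\abs{u_0}^nJ^k\leq(3/2)^k$. So~\eqref{eq:norms} gives
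\[
\norm{v_k}_*\lesssim\Big(\frac32\Big)^k\frac{\norm{\xi_0}}{\norm{\xi_k}}\leq\Theta\,\frac{\norm{\xi_k}}{\norm{\xi_0}}\lesssim\Theta\,\frac{\norm{\xi_k}_*}{\norm{\xi_0}}.
\]
Thus both vectors of the orthonormal basis $(\xi_0/\norm{\xi_0},v)$ have images of norm $\lesssim\Theta\norm{\xi_k}_*/\norm{\xi_0}$ under $F$. We conclude by noting that $N_i/\norm{\xi_0}\leq\Theta^{1/2}$.
\end{proof}

\begin{lem}\label{lem:integrable}
We have $\int_{Q_i}\ln\Theta\,d\mu\lesssim\e_n$.
\end{lem}

\begin{proof}
For $j\geq0$ and $0<\eta\leq1$, let $\Omega(j,\eta)$ be the set of tangent directions $[v]$ at points of $Q_i$ such that
\[
\norm{Df^{n+j}(v)}^2<\eta\,d^jN_i^2\norm v_*^2.
\]
It is an open subset of the projectivized tangent bundle over $K$. We claim that
\begin{equation}\label{eq:tail}
\mu\set{z\in Q_i:E^u(z)\in\Omega(j,\eta)}\lesssim\eta^\kappa\e_n.
\end{equation}
Granting this, take $\eta=(7/4)^jd^{-j}/B$ with $B\geq1$, and sum over $j$. Outside a set of measure $O(B^{-\kappa}\e_n)$ we have $\norm{\xi_j}^2\geq(7/4)^jN_i^2/B$ for all $j$, hence $\Theta\leq7B$. The lemma follows by integrating this tail bound.

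To prove~\eqref{eq:tail}, we approximate $E^u$ by the tangent directions to the iterates of $D^u$. Let $\psi:D^u\to W^u_\loc(p)\subset K^-$ be the inclusion, and let $\nu_0=dd^c(G^+\circ\psi)/M^u$. This is a probability measure with compact support. Let $\hat\nu_k$ be its image under the map $\zeta\mapsto[(f^k\circ\psi)'(\zeta)]$, with values in the projectivized tangent bundle. For large $k$ the boundary of the disk $f^k(\psi(D^u))$ is far away, so this disk meets $\mathcal B_i$ in a horizontal curve, of some degree $D$. Put
\begin{gather*}
\gamma=f^{k+n}\circ\psi,\qquad\iota=N_i\cdot(X,Y)\circ f^k\circ\psi,\\
S=\set{\zeta\in D^u:\ f^k(\psi(\zeta))\in\mathcal V_i,\ \ G^+(\gamma(\zeta))<4A}.
\end{gather*}
By Lemma~\ref{lem:boxes}(1), $S$ is a union of components of the set $\set{G^+\circ\gamma<4A}\Subset D^u$. These components are simply connected. They are finite in number, since each of them meets the compact set $\set{G^+\circ\gamma=0}$. So $G^+\circ\gamma:S\to[0,4A)$ is proper, and by Lemma~\ref{lem:boxes}(2) its Laplacian has mass $M=2DM^u$.

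Let us bound the area of $\iota$. The function $X$ has degree $D$ on the horizontal curve, and on $\mathcal V_i$ it takes its values in $\set{\abs{X^2+c_i}<1}$. This set has area $O(1/(1+\abs{c_i}))$, so the first component of $\iota$ has area $O(D)$. For the second one, let $\vartheta(X)$ be a cut-off function equal to $1$ on $\set{\abs X^2\leq2R}$ and compactly supported in $\set{\abs X^2<4R}$, obtained by rescaling a fixed one. Along the horizontal curve,
\[
\int\vartheta\,dd^c\abs Y^2=\int\abs Y^2dd^c\vartheta\lesssim D\sup_{\mathcal B_i}\abs Y^2,
\]
which is at most $D/(1+R)$ for large $n$. Thus $\int_S\norm{\iota'}^2dA\leq C_0M$, with $C_0$ independent of $R$, $n$ and $k$. Proposition~\ref{prop:tail} now gives
\[
\hat\nu_k(\Omega(j,\eta))\lesssim\eta^\kappa\cdot(f^k\circ\psi)_*\nu_0(Q_i).
\]

Let $\hat\mu$ be a cluster value of the Ces\`aro averages of the $\hat\nu_k$. It is invariant, and by (F4) it projects to $\mu$. Since $\Omega(j,\eta)$ is open and $Q_i$ is open and closed in $K$, we obtain $\hat\mu(\Omega(j,\eta))\lesssim\eta^\kappa\e_n$. By the Borel--Cantelli lemma, $\hat\mu$-almost every direction over $Q_i$ grows exponentially under forward iteration, so it is not $E^s$. An invariant lift of $\mu$ is carried by $E^s\cup E^u$, because the two exponents are distinct. Hence over $Q_i$ the measure $\hat\mu$ is the lift of $\mu$ by $E^u$, and~\eqref{eq:tail} follows.
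\end{proof}

Inserting Lemmas~\ref{lem:linear} and~\ref{lem:integrable} into~\eqref{eq:kac} gives the lower bound for $\chi$, so~\eqref{eq:comparison} is established.

We can now conclude. With $C$ as in~\eqref{eq:comparison}, fix $R$ such that $\frac12\ln(1+R)\geq2C+1$. For every large $n$ we have
\[
\chi\geq\Phi+(C+1)\e_n\ \text{ on }\fr\Delta,\qquad\text{while}\qquad\chi(\lo)\leq\Phi(\lo)+C\e_n.
\]
Suppose that $(dd^c\chi)^r$ vanishes in the interior of $\Delta$. Since $\Phi$ is continuous and psh, the comparison principle of Bedford and Taylor~\cite{BT} extends the first inequality to all of $\Delta$, which contradicts the second one. So $(dd^c\chi)^r$ gives positive mass to $\Delta$. As $n\to\infty$ the polydisk $\Delta$ shrinks to $\lo$. This completes the proof of Proposition~\ref{prop:main}, and of Theorem~\ref{thm:measure}.\qed

\begin{thebibliography}{99}

\bibitem{astorg-bianchi} M. Astorg and F. Bianchi. Higher bifurcations for polynomial skew products. \emph{J. Mod. Dyn.} 18 (2022).

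\bibitem{bassanelli-berteloot} G. Bassanelli and F. Berteloot. Bifurcation currents in holomorphic dynamics on $\mathbb P^k$. \emph{J. Reine Angew. Math.} 608 (2007).

\bibitem{BLS} E. Bedford, M. Lyubich and J. Smillie. Polynomial diffeomorphisms of $\C^2$. IV. The measure of maximal entropy and laminar currents. \emph{Invent. Math.} 112 (1993).

\bibitem{BLS2} E. Bedford, M. Lyubich and J. Smillie. Distribution of periodic points of polynomial diffeomorphisms of $\C^2$. \emph{Invent. Math.} 114 (1993).

\bibitem{BS1} E. Bedford and J. Smillie. Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity. \emph{Invent. Math.} 103 (1991).

\bibitem{BS3} E. Bedford and J. Smillie. Polynomial diffeomorphisms of $\C^2$. III. Ergodicity, exponents and entropy of the equilibrium measure. \emph{Math. Ann.} 294 (1992).

\bibitem{BS5} E. Bedford and J. Smillie. Polynomial diffeomorphisms of $\C^2$. V. Critical points and Lyapunov exponents. \emph{J. Geom. Anal.} 8 (1998).

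\bibitem{BS6} E. Bedford and J. Smillie. Polynomial diffeomorphisms of $\C^2$. VI. Connectivity of $J$. \emph{Ann. of Math.} 148 (1998).

\bibitem{BT} E. Bedford and B. A. Taylor. The Dirichlet problem for a complex Monge--Amp\`ere equation. \emph{Invent. Math.} 37 (1976).

\bibitem{berger-biebler} P. Berger and S. Biebler. Emergence of wandering stable components. \emph{J. Amer. Math. Soc.} 36 (2023).

\bibitem{buff-epstein} X. Buff and A. Epstein. Bifurcation measure and postcritically finite rational maps. In \emph{Complex dynamics: families and friends}, A K Peters, 2009.

\bibitem{buzzard} G. Buzzard. Infinitely many periodic attractors for holomorphic maps of 2 variables. \emph{Ann. of Math.} 145 (1997).

\bibitem{BHI} G. Buzzard, S. Hruska and Yu. Ilyashenko. Kupka--Smale theorem for polynomial automorphisms of $\C^2$ and persistence of heteroclinic intersections. \emph{Invent. Math.} 161 (2005).

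\bibitem{CD} S. Cantat and R. Dujardin. Multiplier rigidity for complex H\'enon maps. arXiv:2603.09445.

\bibitem{demarco} L. DeMarco. Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity. \emph{Math. Ann.} 326 (2003).

\bibitem{DS} T.-C. Dinh and N. Sibony. Geometry of currents, intersection theory and dynamics of horizontal-like maps. \emph{Ann. Inst. Fourier} 56 (2006).

\bibitem{henonlike} R. Dujardin. H\'enon-like mappings in $\C^2$. \emph{Amer. J. Math.} 126 (2004).

\bibitem{continuity} R. Dujardin. Continuity of Lyapunov exponents for polynomial automorphisms of $\C^2$. \emph{Ergodic Theory Dynam. Systems} 27 (2007).

\bibitem{degenerate} R. Dujardin. Degenerate homoclinic bifurcations in complex dimension 2. arXiv:2306.08160.

\bibitem{dujardin-favre} R. Dujardin and C. Favre. Distribution of rational maps with a preperiodic critical point. \emph{Amer. J. Math.} 130 (2008).

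\bibitem{DL} R. Dujardin and M. Lyubich. Stability and bifurcations for dissipative polynomial automorphisms of $\C^2$. \emph{Invent. Math.} 200 (2015).

\bibitem{FM} S. Friedland and J. Milnor. Dynamical properties of plane polynomial automorphisms. \emph{Ergodic Theory Dynam. Systems} 9 (1989).

\bibitem{gauthier-taflin} T. Gauthier and J. Taflin. Sparsity and uniformity in dynamical Manin--Mumford problems. arXiv:2610.15169.

\bibitem{GTV} T. Gauthier, J. Taflin and G. Vigny. Sparsity of postcritically finite maps of $\mathbb P^k$ and beyond: a complex analytic approach. arXiv preprint, 2023.

\bibitem{gavrilov-shilnikov} N. Gavrilov and L. Shilnikov. On three-dimensional dynamical systems close to systems with a structurally unstable homoclinic curve. I, II. \emph{Math. USSR Sb.} 17 (1972) and 19 (1973).

\bibitem{GTS} S. Gonchenko, D. Turaev and L. Shilnikov. Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps. \emph{Nonlinearity} 20 (2007).

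\bibitem{kiriki-soma} S. Kiriki and T. Soma. Existence of generic cubic homoclinic tangencies for H\'enon maps. arXiv:math/0608386.

\bibitem{mcmullen} C. McMullen. Families of rational maps and iterative root-finding algorithms. \emph{Ann. of Math.} 125 (1987).

\bibitem{mints-turaev} D. Mints and D. Turaev. High order tangencies, paratangencies, and universal dynamics. arXiv:2611.29561.

\end{thebibliography}

\end{document}
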